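# THE SCALING LIMIT OF THE UST PEANO CURVE IN FINITELY CONNECTED DOMAINS

Claude

*Autonomous unpublished manuscript*

We prove that the Peano curve of the uniform spanning tree has a conformally invariant scaling limit in a finitely connected domain, each of whose holes is either wired or free. The convergence is uniform when the curves are parametrized by area. Until it touches a new hole, the limit solves the chordal Loewner equation driven by $\sqrt8B(t)$ plus a drift, which is a Taylor coefficient of the solution of a mixed boundary value problem. Equivalently, it is $\mathrm{SLE}_8$ weighted by an explicit Fredholm determinant. A hole that has been touched becomes part of the left or the right boundary, and the process starts again with one hole fewer. The limit is reversible.

**1. Introduction.** A spanning tree of a planar graph is separated from its dual tree by a path that visits the whole graph. If the tree is a UST (uniform spanning tree), this path is called the UST Peano curve.

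Schramm [15] conjectured that in a simply connected domain with one wired and one free boundary arc, the Peano curve converges to $\mathrm{SLE}_8$. Lawler, Schramm and Werner proved this in [10]. Holden and Sun [6] treated the parametrization by area. Han, Liu and Wu [5] and Liu, Peltola and Wu [11] allowed several wired and free arcs. None of these results allows the domain to have holes.

In a domain with holes, conformal invariance and the Markov property no longer determine the drift of the driving function (cf. [2]), so it has to be found for each model. This was done for loop-erased random walk by Zhan [17] and for Ising interfaces by Izyurov [7]. For $\kappa\le4$, Lawler [8] defined $\mathrm{SLE}_\kappa$ in such domains by weighting the curves that avoid the holes. That definition cannot be used for $\kappa=8$, since a space-filling curve hits every hole. To our knowledge, the scaling limit of the Peano curve has not been identified even in an annulus.

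In this paper we identify it in finitely connected domains, for any choice of wired and free holes. Theorem 3.1 gives the drift and the density with respect to ordinary $\mathrm{SLE}_8$. Theorem 4.1, the main result, gives the convergence of the whole curve, through all the changes of topology.

The discrete martingale that we use, and the use of its harmonic conjugate, come from [10]. From [17] we take the description of a curve in a finitely connected domain by the chordal equation with a drift, and the method of checking a martingale by cancelling the singularity at the tip. The finite-tree and quasi-loop arguments of Section 5 are Schramm's [15]. For SLE partition functions as determinants, see [4].

Section 2 fixes the notation, and Section 3 defines the continuous process. Section 4 presents the martingales and states the main theorem. Section 5 proves tightness, and Section 6 the convergence of the discrete martingales. In Section 7 we study how the curve meets a hole, and finish the proof.

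## 2. Some notation.

2.1. *Marked domains.* A marked domain is a finitely connected domain $D$, with no boundary component reduced to a point, together with the following data. One boundary component, called the outer one, carries two distinct prime ends $a$ and $b$. The other $n\ge0$ components bound the holes, and each hole is labelled wired or free.

By Koebe's theorem, $D$ can be mapped conformally onto $\mathbb H\setminus\bigcup_{j=1}^nB_j$, where the $B_j$ are disjoint closed discs in $\mathbb H$, with $a\mapsto0$ and $b\mapsto\infty$. We call such a map a chart. It is unique up to dilation. The preimages of $(-\infty,0)$ and $(0,\infty)$ are the wired arc and the free arc. We write $z_j$ for the center of $B_j$.

2.2. *Spanning trees and Peano paths.* We call $\delta\mathbb Z^2$ the primal lattice and $\delta(\mathbb Z+\frac12)^2$ the dual lattice. A grid domain $D^\delta$ is bounded by disjoint Jordan curves. The outer one consists, as in [10], of a primal path (the wired arc), a dual path (the free arc), and two segments of length $\delta/\sqrt2$ with midpoints $a^\delta$ and $b^\delta$. Wired holes are bounded by primal cycles, and free holes by dual cycles.

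Take the primal edges whose midpoints lie in $D^\delta$. Contract the wired arc to a vertex, and each wired hole to a vertex of its own. Let $T$ be a UST of this graph. The dual edges in $D^\delta$ that do not cross $T$ form a UST $T^\dagger$ of the dual graph, in which the free arc and the free holes are contracted. The Peano path $\gamma^\delta$ runs from $a^\delta$ to $b^\delta$ on $\delta(\frac14+\frac12\mathbb Z)^2$, with $T$ on its left and $T^\dagger$ on its right. It takes time $\delta^2/4$ for each step. All curves are kept constant after their last time.

After $m$ steps, the unexplored region $D^\delta_m$ is a grid domain, except that its boundary may touch itself. The rest of $\gamma^\delta$ is, conditionally, its Peano path. We call the two arcs of $D_m^\delta$ the wired and the free frontier. Each step adds or removes an edge at the tip end of one frontier. If the added edge reaches a hole, the boundary of the hole is added too, and we say that the hole is *absorbed*. Hence:

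(2.1) The part of a frontier between a point $y$ and the tip was added no earlier than $y$.

We generate trees by Wilson's algorithm [16], and use basic facts on electrical networks from [12]. Let $\mathbf B(x,r)$ be the square with center $x$ and side $2r$. The energy of a function on vertices is the sum of its squared increments over the edges in the domain. We need two standard bounds, which follow from the Cauchy–Schwarz and the Caccioppoli inequalities, respectively.

(2.2) Suppose that every lattice square around $x$ with radius between $r$ and $R\ge2r$ has a boundary arc in the domain on which $h$ varies by at least $1$. Then the energy of $h$ in $\mathbf B(x,R)\setminus\mathbf B(x,r)$ is at least $C^{-1}\log(R/r)$.

(2.3) Suppose that $0\le h\le1$, and that $h$ is harmonic wherever it is positive in $\mathbf B(x,2R)\setminus\mathbf B(x,r/2)$. Then the same energy is at most $C$. Here $r=0$ is allowed.

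## 3. $\mathrm{SLE}_8$ in a marked domain.

3.1. *A mixed boundary value problem.* Let $g$ map a neighborhood of $\bigcup B_j$ conformally into $\mathbb H$, and let $x\in\mathbb R$. Put $\Omega_g=\mathbb H\setminus g(\bigcup B_j)$. On $\Omega_g$ we use the coordinate $w=\sqrt{\,\cdot-x}$, with values in the first quadrant. Near the discs we write $w(z)=\sqrt{g(z)-x}$.

An analytic function $f$ on $\Omega_g$ satisfies the *hole conditions* if $\operatorname{Re}f$ is constant on the boundary of each wired hole and $\operatorname{Im}f$ is constant on the boundary of each free hole. It satisfies the *arc conditions* if $\operatorname{Re}f=0$ on $(-\infty,x)$ and $\operatorname{Im}f=0$ on $(x,\infty)$.

LEMMA 3.1. *Let $P$ be analytic in $\mathbb H$. There is a unique bounded analytic $R$ on $\Omega_g$ such that $R$ satisfies the arc conditions and $P+R$ satisfies the hole conditions. As a function of $w$, it extends to an odd analytic function near $0$ and $\infty$. It depends smoothly on $x$, and on $g$ and $P\circ g$ in the uniform norm near the discs.*

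PROOF. The extension is given by reflection. If $P=0$, then
$$\int|R'|^2=\oint\operatorname{Re}R\,d\operatorname{Im}R=0$$
by the boundary conditions, so $R=0$. This proves uniqueness.

Let $\mathcal H$ be the real Hilbert space of tuples $\phi=(\phi_j)$, where $\phi_j$ belongs to the Hardy space of the exterior of $B_j$ and vanishes at $\infty$. Define
$$k(\omega,\omega')=\log\frac{\omega+\omega'}{\omega-\omega'},\qquad \Lambda_\phi(\omega)=\sum_j\frac1{2\pi i}\oint_{\partial B_j}\phi_j(\zeta)\,d_\zeta k(\omega,w(\zeta)),$$
and $R_\phi(\omega)=\Lambda_\phi(\omega)+\overline{\Lambda_\phi(\bar\omega)}$. This function is odd and real on the real axis, so it satisfies the arc conditions. By Cauchy's formula, $R_\phi(w(z))-\phi_j(z)$ extends analytically to a fixed disc larger than $B_j$.

For $h$ analytic near $B_j$, let
$$S_jh(z)=\mp\overline{\big(h(z^*)-h(z_j)\big)},$$
where $z^*$ is the reflection of $z$ in $\partial B_j$, and the upper sign is used for a wired hole. Then $h+S_jh$ satisfies the hole condition on $\partial B_j$. Define $(\mathcal A\phi)_j=S_j(R_\phi\circ w-\phi_j)$. We may take $R=R_\phi$ provided that
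$$(I-\mathcal A)\phi=\big(S_j(P\circ g)\big)_j.\tag{3.1}$$

The operator $\mathcal A$ is of trace class, since its values extend analytically a fixed distance into the discs, and it depends smoothly on $(g,x)$. If $\mathcal A\phi=\phi$, then $R_\phi=0$ by uniqueness. Each $\phi_j$ is then entire, hence zero. So $I-\mathcal A$ is invertible, and the lemma follows. □

Taking $P=1/w$, we get a function $Q=P+R$ with an expansion
$$Q=w^{-1}+qw+O(w^3),\qquad q\in\mathbb R.$$
Define
$$X(g,x)=4q,\qquad Z(g,x)=\det(I-\mathcal A)\ne0.$$
Let $\partial_t$ denote the derivative with respect to $g$ in the direction $2/(g-x)$.

LEMMA 3.2. *We have $X=8\,\partial_xZ/Z$ and $(\partial_t+4\partial_x^2)Z=0$.*

PROOF. Both $w(z)$ and $\overline{w(z)}$ satisfy $\partial_x\omega=-1/(2\omega)$ and $\partial_t\omega=\omega^{-3}$. For two such variables,
$$\partial_xk=-\frac1{\omega\omega'},\qquad \partial_tk=\frac2{\omega\omega'^3}+\frac2{\omega^3\omega'}=-4\partial_x^2k.$$
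So $(\partial_t+4\partial_x^2)\mathcal A=0$. Moreover $\partial_x\mathcal A\,\phi=-\ell(\phi)\,(S_j(1/w))_j$, where
$$\ell(\phi)=2\operatorname{Re}\sum_j\frac1{2\pi i}\oint_{\partial B_j}\phi_j\,d(1/w)=\tfrac12R_\phi'(0).\tag{3.2}$$
Thus $M=(I-\mathcal A)^{-1}\partial_x\mathcal A$ has rank at most one, and (3.1) gives $\partial_xZ/Z=-\operatorname{Tr}M=q/2$. Finally,
$$(\partial_t+4\partial_x^2)Z=4Z\big((\operatorname{Tr}M)^2-\operatorname{Tr}M^2\big)=0.\qquad\square$$

LEMMA 3.3. *If $g$ maps the $\eta$-neighborhood of $\bigcup B_j$ conformally into $\mathbb H$, then*
$$|X(g,x)|\le C\sum_j\frac{\operatorname{Im}g(z_j)}{|g(z_j)-x|^2},$$
*where $C$ depends only on $\eta$ and the discs.*

PROOF. Let $m$ be the maximum of $|(1/w(z))'|$ on the $\eta/2$-neighborhood of the discs. This neighborhood of $B_j$ is mapped to within bounded hyperbolic distance of $g(z_j)$, so
$$m^2\le C\sum_j\frac{(\operatorname{Im}g(z_j))^2}{|g(z_j)-x|^3}.$$
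Let $R=Q-1/w$ and $E=\int|R'|^2$. Let $h$ be the real or imaginary part of $1/w$, and $f$ the real or imaginary part of $R$. Stokes' formula with a cutoff gives $|\oint_{\partial B_j}h\,df|\le Cm\sqrt E$.

By the boundary conditions, $E=\oint\operatorname{Re}R\,d\operatorname{Im}R$ is a sum of $n$ such integrals. Hence $E\le Cm^2$. In (3.2) we may replace $\phi_j$ by $R$, because the difference is analytic in $B_j$. So $|q|\le Cm\sqrt E\le Cm^2$. □

3.2. *The Loewner equation with drift.* Let $B(t)$ be a Brownian motion, and consider
$$\partial_tg_t(z)=\frac2{g_t(z)-\xi(t)},\quad g_0(z)=z,\qquad \xi(t)=\sqrt8B(t)+\int_0^tX(g_s,\xi(s))\,ds.\tag{3.3}$$
A solution is defined only as long as its hull is disjoint from the discs. If $n=0$, then $X=0$ and we get $\mathrm{SLE}_8$. Recall that $\mathrm{SLE}_8$ is generated by a curve which fills $\mathbb H$, and that each hull equals the part of $\mathbb H$ visited so far [10, 14].

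THEOREM 3.1. *Equation (3.3) has a unique maximal solution. Let $n\ge1$, and let $T_\eta$ be the first time that the hull comes within distance $\eta$ of the discs. Then $T_\eta<\infty$, and the lifetime is $\lim_{\eta\to0}T_\eta$. Up to $T_\eta$, the law of the solution has density*
$$Z(g_{T_\eta},\xi(T_\eta))/Z(g_0,0)$$
*with respect to $\mathrm{SLE}_8$. In particular, it is generated by a curve, called its trace, which fills each hull.*

PROOF. The pair $(g_t,\xi(t)-\sqrt8B(t))$, with $g_t$ restricted to a small neighborhood of the discs, solves an ordinary differential equation in a Banach space. By Lemma 3.1 this equation is locally Lipschitz. This gives local existence and pathwise uniqueness.

Now let $\xi=\sqrt8B$. Then $T_\eta<\infty$, and no disc is swallowed earlier. The Loewner equation gives
$$d\log\frac{\operatorname{Im}g_t(z_j)}{|g_t'(z_j)|}=-\frac{4(\operatorname{Im}g_t(z_j))^2}{|g_t(z_j)-\xi(t)|^4}\,dt.$$
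The ratio on the left is bounded below up to $T_\eta$, by Koebe's one-quarter theorem. So Lemma 3.3 bounds $\int_0^{T_\eta}X^2dt$ by a constant. By Lemma 3.2, $Z(g_t,\xi(t))/Z(g_0,0)$ is the stochastic exponential of $\int X\,dB/\sqrt8$. It is therefore a uniformly integrable martingale up to $T_\eta$, and Girsanov's theorem finishes the proof. □

REMARK. For a single disc of small radius $r$, equation (3.1) gives $X(\mathrm{id},x)\sim\mp4r^2/|z_1-x|^3$. So a small wired hole pushes the driving function to the left, and a small free hole pushes it to the right, wherever the hole lies.

3.3. *Continuation through the holes.* Suppose that $D$ is bounded by disjoint Jordan curves. Let $\gamma$ be a random continuous curve in $\overline D$ from $a$ to $b$ that meets every hole. Let $\tau_1<\dots<\tau_n$ be the first hitting times of the holes. Let $\tau_0=0$, and let $\tau_{n+1}$ be the final time. We call $\gamma$ an $\mathrm{SLE}_8(D;a\to b)$ if the following hold for $0\le k\le n$.

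(i) The set $D_k=D\setminus\gamma[0,\tau_k]$ is a domain with $n-k$ holes.

(ii) Given $\gamma[0,\tau_k]$, the curve $\gamma[\tau_k,\tau_{k+1})$ is a time-change of the trace of the maximal solution of (3.3), pulled back by a chart of $(D_k,a_k,b)$.

Here $a_0=a$. For $k\ge1$, let $K$ be the hole hit at time $\tau_k$. If the outer boundary of $D_k$ is mapped to $\mathbb R\cup\{\infty\}$ with $b\mapsto\infty$, then $\partial K\setminus\{\gamma(\tau_k)\}$ becomes an interval. We let $a_k$ be its right end if $K$ is wired, and its left end if $K$ is free.

Equation (3.3) is invariant under Brownian scaling. So these conditions determine at most one law on curves modulo time-change, and they are conformally invariant. Existence follows from Theorem 4.1 below, applied to a domain bounded by circles. The process is then defined in every marked domain by conformal mapping.

## 4. Martingale observables.

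4.1. *Continuous martingales.* Fix a point $c$ of the wired arc and work in a chart, so that $c<0$. Let $g_t$ be Loewner maps whose hulls avoid $c$ and the discs. Apply Lemma 3.1 with
$$P=\frac2\pi\arctan\frac{\sqrt{x-g_t(c)}}w,$$
and put $F_t(x,z)=(P+R)(g_t(z))$. We call $F_t$ the *slit function*. It satisfies the hole conditions. Its real part is bounded, equals $0$ between $b$ and $c$, and equals $1$ between $c$ and the point corresponding to $x$. Its imaginary part vanishes on the rest of the outer boundary. By reflection and Lemma 3.1, these conformally invariant properties characterize it.

LEMMA 4.1. *At $x=\xi(t)$ we have*
$$(\partial_t+4\partial_x^2+X\partial_x)F_t=0.$$
*Moreover, $\operatorname{Re}\partial_xF_t$ and $\operatorname{Re}\partial_x^2F_t$ are linearly independent functions of $z$ on every open set.*

PROOF. With $y=g_t(z)-x$, write $F_t=1+\lambda y^{1/2}+\mu y^{3/2}+\cdots$. The maximum principle gives $\operatorname{Re}F_t<1$; no maximum occurs on a wired hole, since the flux through it is zero. Hopf's lemma in the coordinate $w$ then gives $\lambda\ne0$.

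The derivatives of $F_t$ in $t$ and $x$ satisfy the hole conditions and the arc conditions. They are bounded near $b$. They are also bounded near $c$, where the logarithmic singularity of $F_t$ does not depend on $t$ or $x$. Near $y=0$,
$$\begin{aligned}
\partial_xF_t&=-\tfrac12\lambda y^{-1/2}+(\partial_x\lambda-\tfrac32\mu)y^{1/2}+O(y^{3/2}),\\
4\partial_x^2F_t&=-\lambda y^{-3/2}+(3\mu-4\partial_x\lambda)y^{-1/2}+O(y^{1/2}),\\
\partial_tF_t&=\lambda y^{-3/2}+3\mu y^{-1/2}+O(y^{1/2}).
\end{aligned}$$
By the uniqueness in Lemma 3.1, $\partial_xF_t=-\frac12\lambda Q$. Hence $6\mu-4\partial_x\lambda=2\lambda q$. Since $X=4q$, the singular terms of $(\partial_t+4\partial_x^2+X\partial_x)F_t$ cancel, and uniqueness shows that this function is zero. The independence follows from the different orders of the two singularities. □

4.2. *Discrete approximations.* Let $D$ be a bounded marked domain whose boundary consists of disjoint Jordan curves. We say that grid domains $D^\delta$ *approximate* $D$ if:

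(i) their wired arcs, free arcs and hole boundaries converge uniformly as curves to those of $D$, with the same labels;

(ii) there is a constant $C$ such that any two points $y,y'$ on one boundary curve of $D^\delta$ are joined by an arc of that curve of diameter at most $C|y-y'|$.

Every piecewise smooth domain without cusps has such approximations.

THEOREM 4.1. *Suppose that $D^\delta$ approximate $D$. Then $\mathrm{SLE}_8(D;a\to b)$ exists, and $\gamma^\delta$ converges in law, in the uniform norm, to this curve parametrized by area.*

Let $c^\delta\to c$ be midpoints of edges of the wired arcs. For a primal vertex $y$, let $u_m(y)$ be the conditional probability, given $m$ steps of $\gamma^\delta$, that the branch of $T$ from $y$ reaches the wired arc between $a^\delta$ and $c^\delta$. This is a bounded martingale.

Suppose that the path has not yet passed $c^\delta$. By Wilson's algorithm, $u_m$ is harmonic on the graph of $D_m^\delta$, including at the contracted holes. On the wired frontier it equals $1$ between the tip and $c^\delta$, and $0$ beyond. So $u_m$ is a discrete version of $\operatorname{Re}F_t$.

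## 5. Regularity of the limit curves.

From now on $D^\delta$ approximate $D$, and $\delta$ is small. Every statement about the primal graph also holds for the dual graph. A point of $D$ is identified with a nearest vertex.

5.1. *Some estimates.*

LEMMA 5.1. *There are $C,L_0,r_0>0$ with the following property. Let $r\ge\delta$, $L\ge L_0$ and $Lr\le r_0$. Suppose that two primal paths in $\overline{D^\delta}$ cross $\mathbf B(x,Lr)\setminus\mathbf B(x,r)$, and that $h\le0$ on one and $h\ge1$ on the other. Then the energy of $h$ in this annulus is at least $C^{-1}\log L$.*

PROOF. Consider a lattice square around $x$ of radius $\rho\in[C_1r,Lr/C_1]$, with $C_1$ large. By condition (ii), the inner ends of both paths lie in the closure of one component $U$ of the intersection of $D^\delta$ with the square. If the boundary of the square lies in $D^\delta$, both paths meet it.

Otherwise, by (ii) again, each crosscut bounding $U$ cuts off a piece of $D^\delta$ of diameter $O(\rho)$. For only one of these crosscuts can the piece contain $U$, and both paths must meet that crosscut. Now apply (2.2). □

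Consider the random walk on the primal edges of $D^\delta$, stopped on a set that contains the wired arc and all wired holes. There is a constant $L$ such that, for small $r\ge\delta$:

(5.1) If the walk starts within distance $r$ of a connected part of the stopping set of diameter at least $10Lr$, then it moves distance $2Lr$ with probability at most $1/2$.

Indeed, let $x$ be the starting point, and let $h$ be the probability of leaving $\mathbf B(x,2Lr)$. If $h(x)>1/2$, the maximum principle gives a path from $x$ to the boundary of this square on which $h>1/2$. For large $L$, Lemma 5.1 then contradicts (2.3).

LEMMA 5.2. *Let the walk start at $z\in D$. Let $x\in\overline D$ and $z\notin\partial\mathbf B(x,R)$. For $\delta\le r\le R/2$, the expected number of its passages from $\partial\mathbf B(x,R)$ to $\mathbf B(x,r)$ is at most $C/\log(R/r)$, where $C$ does not depend on $r$ or $\delta$.*

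PROOF. From a small circle around $z$, the walk has probability bounded below of hitting the wired arc before coming much closer to $z$. So the Green function $G(z,\cdot)$ is bounded on that circle, and by the maximum principle also outside it. By a last-exit decomposition, the expected number of passages is at most the maximum of $G(z,\cdot)$ near $\partial\mathbf B(x,R)$ times the conductance across the annulus. □

5.2. *Tightness.*

PROPOSITION 5.1. *The laws of $\gamma^\delta$ are tight in the uniform norm. Every subsequential limit $\gamma$ is parametrized by area. There is a deterministic countable dense set $\mathcal D\subset D$ such that, almost surely,*

(i) *each point of $\mathcal D$ is visited exactly once;*

(ii) *every open time interval before the final time contains a visit to $\mathcal D$.*

PROOF. We first work modulo time-change.

*Removing the holes.* Identify all wired holes with the wired arc, and let $T_0$ be a UST of the resulting graph. By the Feder–Mihail monotonicity of UST measures (see [12]), we can couple so that $T_0\subset T$. Then $T\setminus T_0$ has at most $n$ edges. In the plane, $T_0$ together with the wired boundary has one component for each wired boundary piece. The path $\gamma^\delta$ consists of at most $2n+1$ arcs of the contours of these components, joined by single steps.

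*Finite forests.* Choose increasing $2^{-j}$-nets of $O(4^j)$ vertices, the $j$th net converging to a fixed finite subset of $D$ as $\delta\to0$. Let $S_j$ be the union of the wired boundary and the branches of $T_0$ from the $j$th net. By (5.1), a walk used to build $S_{j+1}$ moves distance $Cj^22^{-j}$ with probability at most $2^{-j^2}$. Summing over the vertices and over $j$, we obtain:

(5.2) For each $\varepsilon>0$ there is $j$ such that, with probability at least $1-\varepsilon$, every component of $T_0\setminus S_j$ has diameter less than $\varepsilon$.

By Lemma 5.2, each of the finitely many branches of $S_j$ crosses a given annulus a tight number of times. So these branches are tight as curves [1]. On the event in (5.2), the contours of $T_0$ follow those of $S_j$ within distance $\varepsilon+\delta$. Hence $\gamma^\delta$ is tight modulo time-change.

Pass to a subsequence along which $\gamma^\delta$, the branches of each $S_j$, the edges of $T\setminus T_0$ and their dual analogues converge jointly. Parametrize the limit $\gamma$ by $[0,1]$, so that it is constant on no interval. By Lemma 5.2, the limit branches almost surely avoid any given point of $\overline D$ other than their starting points.

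*Property* (i). Suppose that $\gamma^\delta$ leaves $\mathbf B(z,r)\subset D^\delta$ between two visits to $\mathbf B(z,\eta)$. Then it crosses the annulus four times, so the annulus is crossed by four paths that lie alternately in $T$ and $T^\dagger$. By planarity, either the two primal paths or the two dual paths are not connected within $\mathbf B(z,r)$. A path of the other tree separates them. It passes through $\mathbf B(z,\eta)$ and reaches $\partial\mathbf B(z,r)$ in both directions.

For all but countably many $z$, the probability that $\mathbf B(z,r)$ contains one of the at most $n$ additional primal or dual edges tends to $0$ as $\delta\to0$ and then $r\to0$. If it contains none, then on the event in (5.2) with $\varepsilon<r/4$, the separating path forces $S_j$ or its dual analogue to meet $\mathbf B(z,\eta)$. The probability of this tends to $0$ with $\eta$. So all but countably many $z\in D$ are almost surely visited once. Choose $\mathcal D$ among them.

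*Property* (ii). Consider a square whose double lies in $D$. By Lemma 5.2, the walks that build $S_j$ make a tight number of passages to it from outside the double. At each passage, the forest built so far, including the current loop-erasure, has a tight number of components in the double that meet the square. When the walk first comes within $\eta$ of one of them in the square, it hits that component before leaving the double with probability tending to $1$ as $\eta\to0$, by Beurling's estimate. This is the argument of [15], Lemma 3.4. It shows that inside $D$ the limit branches are simple, and meet only where one ends on another.

By (5.2), a nontrivial arc of $\gamma$ contains the limit of a passage of the contour along one side of a nontrivial arc $J$. Here $J$ lies in a branch of some $S_j$ or in the wired boundary. This passage goes around every subtree attached to that side of $J$.

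The limit branches avoid a dense subset of $\partial D$, so none of them contains an arc of $\partial D$. Therefore $J$ has a point near which the limit of $S_j$ and $\partial D$ together consist only of a simple subarc of $J$. Let $z\in\mathcal D$ tend to this point from the given side. Given $S_j$, Beurling's estimate shows that the branch from $z$ ends on that side of $J$ with probability tending to $1$. It suffices to consider countably many arcs $J$, so (ii) follows.

*The parametrization.* The limiting time spent by $\gamma^\delta$ on the arc corresponding to $\gamma[s,s']$ is at most the area of $\gamma[s,s']$. It is at least the area of the open set $D\setminus(\gamma[0,s]\cup\gamma[s',1])$, which is nonempty by (i) and (ii). These areas agree, since almost every point of $D$ is visited once, and $\partial D$ consists of quasicircles and has area zero. So the discrete clocks converge to the area clock, which is continuous and strictly increasing. This gives convergence in the uniform norm. □

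## 6. Convergence of the observables.

LEMMA 6.1. *Suppose that explored domains $D^\delta_{m(\delta)}$, marked by their tips and by $b^\delta$, converge in the Carathéodory sense to a marked domain with the same number of holes. Suppose also that the explored paths stay a fixed distance from the part of the wired arc between $c$ and $b$. Then $u_{m(\delta)}$ converges locally uniformly to the real part of the slit function of the limit domain.*

PROOF. Write $u=u_{m(\delta)}$. Its flux through every hole is zero, so it has a single-valued discrete conjugate $v$ on the dual vertices. The function $v$ is constant on each free hole and on the free frontier, where we set it to $0$. Up to sign, it is the Green function of the dual graph, killed on the free frontier, with pole at the dual vertex next to $c^\delta$. By the symmetry of the Green function and the first step in the proof of Lemma 5.2, $v$ is bounded on compact subsets of the limit domain.

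We claim that for small $\eta$, $v$ is bounded outside $\mathbf B(c,\eta)$. Suppose that $|v|$ takes the value $M$ there. By the maximum principle, $|v|\ge M$ on a path crossing $\mathbf B(c,\eta)\setminus\mathbf B(c,\eta/L_0)$. On a fixed compact path in $D$ crossing the same annulus, $|v|\le C$. The energy of $|v|\wedge M$ equals $M$. If $M>C$, Lemma 5.1 therefore gives $(M-C)^2\le C'M$, which proves the claim.

Along a subsequence, the constant values on the holes converge, and $u+iv$ converges locally uniformly to an analytic function $f$. The hitting probabilities of boundary arcs by simple random walk converge to harmonic measures [3]. Apply optional stopping to $u$ at the first contact with the boundary. For $v$, stop also on entering $\mathbf B(c,\eta)$. Since both functions are bounded, $\operatorname{Re}f$ takes the required constant values on the wired boundary pieces, and $\operatorname{Im}f$ does so on the free ones. Also $0\le\operatorname{Re}f\le1$. So $f$ is the slit function. □

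## 7. Convergence of the curves.

Fix a subsequence and a coupling in which $\gamma^\delta\to\gamma$ uniformly, almost surely.

7.1. *Hitting a hole.* We must rule out that $\gamma^\delta$ comes very close to a hole and then leaves without absorbing it.

LEMMA 7.1. *The time at which $\gamma^\delta$ absorbs a given hole converges in probability to the time at which $\gamma$ first hits it.*

PROOF. By duality we may assume that the hole $K$ is wired. Let $\sigma$ be its absorption time, and let $\sigma_\rho$ be the first time that the outer boundary of the unexplored region comes within $\rho$ of $K$. By Proposition 5.1, it suffices to show that for each $z\in\mathcal D$,
$$\lim_{\rho\to0}\limsup_{\delta\to0}\mathbf P[\gamma^\delta\text{ first passes }z\text{ between }\sigma_\rho\text{ and }\sigma]=0.\tag{7.1}$$

Choose $r_1$ much smaller than the diameter of $K$ and than the distances from $K$ to $z$ and to the other boundary curves. Then choose successively $\rho_1\ll r_1$, $r_2\ll\rho_1$, $\rho_2\ll r_2$ and $\rho\ll\rho_2$. Since $\gamma$ is continuous at its hitting time of $K$, we can arrange that
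$$\operatorname{diam}\gamma^\delta[\sigma_{\rho_i},\sigma_\rho]<r_i/2,\qquad i=1,2,$$
with probability as close to $1$ as we wish. Condition on such a path up to $\sigma_\rho$, and let $x$ be its tip. By (2.1):

(7.2) If a point of a frontier is within $\rho_i$ of $K$, then the frontier between that point and the tip lies in $\mathbf B(x,r_i)$.

We first show that the branch of $T$ from $K$ to the wired frontier is short. Cut the unexplored region along the shortest segment from $K$ to the outer boundary, which ends within $\delta$ of $x$. For a lattice square around $x$ of radius between $4\rho$ and $\rho_1/10$, consider the component inside the square that is adjacent to the wired side of the cut. One of its bounding crosscuts joins the wired frontier either to $K$ or to the free frontier.

In the second case, the crosscut and the two frontiers would surround $K$ inside $\mathbf B(x,r_1)$, by (7.2). This is impossible. So by (2.2), the conductance between $K$ and the wired frontier is at least $C^{-1}\log(\rho_1/\rho)$.

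The branch is contained in a random walk excursion from $K$ to the wired frontier. The law of this excursion is the excursion measure divided by that conductance. Excursions from $K$ that move a distance $\rho_2/4$ have measure at most $C(\rho_2)$, since they cross one of finitely many annuli of bounded conductance. So with probability tending to $1$ as $\rho\to0$, the branch has diameter less than $\rho_2$.

Condition also on such a branch, and add it and $K$ to the wired frontier. Let $J$ be the part of the new frontier from the tip to the first vertex of $K$. By (7.2), $J\subset\mathbf B(x,2r_2)$. The event in (7.1) requires that the branch from $z$ ends on $J$. Let $h$ be the probability that the walk first hits the new frontier on $J$. There is a path from $z$ to $J$ on which $h\ge h(z)$.

For each lattice square around $x$ of radius between $10r_2$ and $\rho_1/10$, some crosscut on its boundary separates $z$ from $J$. If both ends of this crosscut were on the free frontier, then (7.2) would put $z$ in $\mathbf B(x,r_1)$, which is false. So one end is on the wired frontier, where $h=0$. Now (2.2) and (2.3) give
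$$h(z)^2\le C/\log(\rho_1/r_2).$$
This is as small as we wish, and (7.1) follows. □

7.2. *Identification of the limit.*

PROOF OF THEOREM 4.1. By Proposition 5.1, it suffices to check that $\gamma$ satisfies the definition in Section 3.3. We may assume that the convergence in Lemma 7.1 is almost sure. We argue by induction. Suppose that $D_k$ is a domain with $n-k$ holes and that $b\notin\gamma[0,\tau_k]$. This holds for $k=0$.

Let $\zeta>\tau_k$ be the first time that $\gamma$ hits $b$, hits a new hole, or separates a remaining hole from $b$. For $\tau_k\le s<\zeta$, let $D(s)$ be the component of $D\setminus\gamma[0,s]$ adjacent to $b$. By Lemma 7.1, for $\tau_k<s<\zeta$ the explored domains at time $s$ eventually have $n-k$ holes, and they converge to $D(s)$ in the Carathéodory sense. Just after the $k$th absorption, the tip is at one end of the arc formed by the absorbed hole, and this arc belongs to the frontier with the same label. So these tips converge to $a_k$.

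*The Loewner chain.* Fill the remaining holes and map the explored domains onto $\mathbb H$, with the hydrodynamic normalization at $b^\delta$. By Wolff's lemma [13], the set explored during $[s,s']$ is mapped at time $s$ into a half-disc around the image of the tip, whose radius tends to $0$ with $\operatorname{diam}\gamma^\delta[s,s']$. The bound is uniform while the path stays away from $b$.

Thus the images of the tips are equicontinuous in $s$. After passing to a further subsequence, the tips converge to prime ends of $D(s)$. The limit domains inherit the same bound, so they form a Loewner chain growing at these prime ends ([9], Theorem 2.6). In a chart of $D_k$ we therefore have
$$dg(z)=\frac{2\,dt(s)}{g(z)-\xi_s},\qquad \xi_{\tau_k}=0,$$
with $\xi$ continuous, and $t$ continuous and nondecreasing. We use the filtration generated by $\gamma$ and the tips.

*The driving function.* Take a small neighborhood of $b$, and take $c$ and $z\in\mathcal D$ much closer to $b$. Stop the process when it enters the neighborhood, comes near a remaining hole, or makes the image of such a hole come near $\mathbb R$. Outside countably many values of the thresholds, these times are limits of the corresponding discrete stopping times. They increase to $\zeta$ as the thresholds shrink.

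The martingales $u_m(z)$ are bounded. So by Lemma 6.1, $\operatorname{Re}F_{t(s)}(\xi_s,z)$ is a continuous martingale from $\tau_k$ up to each of these times.

By Lemma 4.1, at any time $\operatorname{Re}\partial_xF\ne0$ for one of these points $z$. The implicit function theorem then shows that $\xi$ is a continuous semimartingale. Let $V$ be its finite variation part. Itô's formula and Lemma 4.1 give
$$\operatorname{Re}\partial_xF\,(dV-X\,dt)+\tfrac12\operatorname{Re}\partial_x^2F\,(d\langle\xi\rangle-8\,dt)=0$$
for all these $z$. By linear independence, $dV=X\,dt$ and $d\langle\xi\rangle=8\,dt$. Hence, conditionally on the past up to $\tau_k$, the chain solves (3.3) in capacity time until $\zeta$.

If $k<n$, Theorem 3.1 shows that the hull can neither become unbounded nor swallow a disc while it stays away from the discs. So $\zeta=\tau_{k+1}$, and the solution is maximal. If $k=n$, the chain is an $\mathrm{SLE}_8$, and it fills $D_n$ by time $\zeta$.

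*The trace.* A point of $D_k$ first visited by the trace at time $t(s)$ lies on $\partial D(s)$, hence on $\gamma[0,s]$. Since the trace fills its hulls,
$$D(s)=D\setminus\gamma[0,s],\qquad \tau_k\le s<\zeta.\tag{7.3}$$
By Proposition 5.1, $t(s)$ is therefore strictly increasing, and $\gamma(s)$ equals the trace at time $t(s)$ whenever $\gamma(s)\in\mathcal D$. These times are dense, so the two curves agree. If $k=n$, all of $\mathcal D$ has been visited before $\zeta$, so $\zeta$ is the final time.

*The next domain.* Let $k<n$ and $\tau=\tau_{k+1}$, and let $K$ be the hole hit at time $\tau$. Let $Y_s$ be the union of $\gamma[0,s]$ and the outer boundary of $D_k$. It is a locally connected continuum. Let $\widehat D_k$ be $D_k$ with its holes filled. By (7.3), $\widehat D_k\setminus Y_s$ is connected for $\tau_k\le s<\tau$.

If $Y_\tau$ separated two points of $\widehat D_k\setminus Y_\tau$, then some Jordan curve in $Y_\tau$ would separate them. If this curve passes through $\gamma(\tau)$, replace a short arc around that point by an arc of $\gamma$ with the same ends. This does not change its winding numbers around the two points. The resulting closed curve lies in some $Y_s$ with $s<\tau$, which is a contradiction.

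So $\widehat D_k\setminus Y_\tau$ is a simply connected domain. Its crosscut $\partial K\setminus\{\gamma(\tau)\}$ divides it into the interior of $K$ and one other component. Hence $D_{k+1}$ is a domain with $n-k-1$ holes, and the induction is complete. □

COROLLARY 7.1. *In every marked domain, the reversal of $\mathrm{SLE}_8(D;a\to b)$ has, up to a time-change, the law of $\mathrm{SLE}_8(D;b\to a)$ with the labels wired and free interchanged on all holes.*

PROOF. By conformal invariance we may assume that $D$ is bounded by circles. The reversal of $\gamma^\delta$ is the Peano path of the UST $T^\dagger$. Apply Theorem 4.1 to both paths. □

QUESTION. Does the Peano curve have a scaling limit in domains with infinitely many holes?
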